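\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,times,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}
\def\la{\langle}\def\ra{\rangle}\def\eps{\varepsilon}\def\ups{\upsilon}
\def\de{{\rm d}}\def\ALG{\mathsf{ALG}}
\def\cS{\mathcal S}\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cG{\mathcal G}
\def\cC{\mathcal C}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cV{\mathcal V}\def\cI{\mathcal I}

\title{Algorithmic Thresholds for Reversible Markov Chains\\ on Mixed Spherical Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

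\begin{document}
\maketitle

\begin{abstract}
We study Markov chain Monte Carlo on mixed spherical spin glasses, started independently of the disorder and run for time $\exp(cN^{1/3})$. We prove two impossibility results for Langevin dynamics, simulated annealing, and Metropolis chains with arbitrary disorder-independent proposals. First, the energy never exceeds the threshold $\ALG$ of Lipschitz algorithms. Second, no well-conditioned approximate critical point is found, at any energy, unless the model is topologically trivial. The trivialization threshold is therefore exactly where the time needed to find such a point jumps from constant to superpolynomial.

The proofs rest on an entropy inequality, which shows that a reversible chain hardly responds to uniformly small changes of its potential, however long it runs. This lets us treat the cubic and higher disorder as fresh in every direction that the chain has not explored.
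\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

A main purpose of studying random landscapes is to predict what dynamics will do on them. For spherical spin glasses, Huang and Sellke \cite{HS23b} achieved this in the \emph{topologically trivial} phase. They showed that above an explicit external field strength there are boundedly many critical points, all well-conditioned, and that low temperature Langevin dynamics approaches the global maximum in constant time.

This paper treats the other side of that threshold. There the dynamics is expected to wander among marginal states for a very long time, missing the stable and the high-lying local maxima \cite{CK93,BAKZ22}.

\paragraph*{Landscapes and Dynamics}
The best known polynomial time algorithms reach an explicit energy $\ALG$, which is often below the maximum \cite{Sub21,AMS21,Sel21}. The branching overlap gap property shows that no algorithm with dimension-free Lipschitz constant does better \cite{HS21,HS23a}. This covers Langevin dynamics run for \emph{bounded} time \cite{Sel23}. For bounded time and zero external field, \cite{HS25} also shows that Langevin dynamics finds no stable local maximum. These arguments use stability estimates that deteriorate exponentially with the running time.

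Bottleneck arguments do reach exponential times \cite{GJ19,AMS23}. They show that a chain started in a deep well stays there, and leave open whether a randomly started chain finds such a well. Two questions remain.
\begin{enumerate}[label=(\arabic*)]
\item Can Langevin dynamics, or a better designed Markov chain, beat $\ALG$ in polynomial time?
\item Is topological trivialization \emph{necessary} for these chains to find a stable optimum in polynomial time?
\end{enumerate}

\paragraph*{Our Results}
We answer both questions, for every finite mixture and every external field strength. Theorem~\ref{thm:energy} shows that a broad class of reversible chains stays below $\ALG$ until time $\exp(cN^{1/3})$. Theorem~\ref{thm:wells} shows that outside the trivial phase they find no stable critical point in that time. For Langevin dynamics with a weak non-zero field, the latter question was raised in \cite{HS25} already for bounded times.

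\paragraph*{Proof Techniques}
We do not use an overlap gap property, or stability of trajectories. Our starting point is Lemma~\ref{lem:entropy}: changing the log-density of a reversible chain by $o(1)$ in supremum norm changes the law of suitable path statistics by a factor $e^{o(N)}$. The reason is that the response is controlled by the total entropy production, which is $O(N)$ at all times.

Next, say a direction is hidden if it has overlap $o(N^{-1/3})$ with every point examined so far. A cubic perturbation in hidden directions changes the log-density by $o(1)$ along the trajectory. The cubic and higher disorder in these directions therefore behaves as if it were independent of the past. Hiding a given vector requires subtracting from it about $N^{2/3}$ points of the trajectory. Until time $\exp(o(N^{1/3}))$ there are only $e^{o(N)}$ ways to choose them.

Finally we join the origin to any visited point by a path with small orthogonal increments, along which the remaining displacement is always hidden. A potential function along this path gives the energy bound. A first moment bound of Kac--Rice type on each band along the path rules out stable critical points.

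Several ingredients have precedents. The entropy computation is of the kind used for time reversal in \cite{Fol85}, and steady-state response is bounded by dissipation in \cite{PAE24}. The use of insensitivity to control adaptively chosen statistics comes from differential privacy \cite{DFH15}. Paths with orthogonal increments come from \cite{Sub21}. Section~\ref{sec:wells} is modeled on the shrinking bands argument of \cite[Section 6]{HS23b}, run backwards.

\paragraph*{Connections to Algorithms}
Our bounds allow non-local moves and auxiliary variables, and the running time is long enough to read the entire disorder many times. We expect them to hold until time $e^{cN}$, but do not prove this. We also do not treat zero temperature, Ising spins, several species, or proposals that depend on the disorder.

\subsection{Model Description}

Fix $P\ge3$ and $\gamma_1,\dots,\gamma_P\ge0$ with $\gamma_P>0$. For independent standard Gaussian tensors $G^{(p)}$, let
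\[
H(x)=N^{-1/2}\sum_{p=1}^P\gamma_p\la G^{(p)},x^{\otimes p}\ra,\qquad \xi(q)=\sum_{p=1}^P\gamma_p^2q^p,
\]
so that $\E H(x)H(x')=\xi(\la x,x'\ra)/N$. We work on the \emph{unit} sphere $\cS\subseteq\R^N$; the usual Hamiltonian is $H_N(\sigma)=NH(\sigma/\sqrt N)$. The term $p=1$ is the external field. The parameters of the algorithms below may depend on $N$, but not on $H$.

\begin{definition}
\textbf{Langevin dynamics} with schedule $\beta_t\in\R$ is the diffusion $(x_t)$ on $\cS$ with generator $N^{-1}\Delta_{\cS}+\beta_t\nabla_{\cS}H\cdot\nabla_{\cS}$, with $x_0$ independent of $H$.
\end{definition}

\begin{definition}
A \textbf{Metropolis chain} is specified by a standard probability space $(\Omega,\nu)$, measurable maps $x^1,\dots,x^\ell:\Omega\to\cS$, and, for each step $t$, a $\nu$-reversible proposal kernel $\mathsf q_t$ and functions $\beta^0_t,\dots,\beta^\ell_t:\Omega\to\R$. Set
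\[
f_t(\omega)=N\Big(\beta^0_t(\omega)+\sum_{j=1}^\ell\beta_t^j(\omega)H(x^j(\omega))\Big).
\]
The chain starts from $\nu$. At step $t$ it proposes $\omega'\sim\mathsf q_t(\omega,\cdot)$ and accepts with probability $\min(1,e^{f_t(\omega')-f_t(\omega)})$.
\end{definition}

\begin{definition}
Either algorithm is \textbf{$\Lambda$-admissible} if its parameters are piecewise constant in $t$ with at most $N^{2/3}$ changes, and the initial norm of $\beta_t$ plus its total variation is at most $\Lambda$. For Metropolis chains the norm is $\sum_j\|\beta^j\|_\infty$, and we also require $\ell\le\Lambda$.
\end{definition}

This includes staircase simulated annealing, simulated tempering, and random-scan parallel tempering with boundedly many replicas. Langevin dynamics \emph{reaches} the points $x_t$. A Metropolis chain \emph{reaches} the points $x^j(\omega)$ of every state that it visits or proposes.

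\subsection{Basic Notations and Conventions}

The algorithmic threshold is
\[
\ALG=\begin{cases}\sqrt{\xi'(1)},&\xi'(1)\ge\xi''(1),\\[2pt]
q_*\sqrt{\xi''(q_*)}+\int_{q_*}^1\sqrt{\xi''(q)}\,\de q,&\xi'(1)<\xi''(1),\end{cases}
\]
where $q_*\in[0,1)$ solves $\xi'(q_*)=q_*\xi''(q_*)$. The strongly trivial phase of \cite{HS23b} is $\xi'(1)>\xi''(1)$.

\begin{definition}
A point $x\in\cS$ is \textbf{$(\gamma,\eps)$-stable} if $|\nabla_{\cS}H(x)|\le\eps$ and $|\la\nabla H(x),x\ra|\ge2\sqrt{\xi''(1)}+\gamma$.
\end{definition}

By Fact~\ref{fac:good} below, the second condition says that the bulk spectrum of the Riemannian Hessian stays at distance $\gamma-o(1)$ from zero. Thus all well-conditioned approximate critical points in the sense of \cite{HS23b} are stable, and outlier eigenvalues are allowed as well.

We write $P_m$ for the projection onto $m^\perp$, and $\|r\|_B^2=\la r,Br\ra$. Norms $\|h\|_{C^2}$ are taken on the unit ball. Constants $c,C$ do not depend on $N$ and may change between lines.

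\subsection{Main Results on Reversible Chains}

\begin{theorem}\label{thm:energy}
For any $\xi$, $\eps>0$ and $\Lambda$ there is $c>0$ such that the following holds for large $N$. For any $\Lambda$-admissible algorithm, with probability at least $1-e^{-cN}$, every point $x$ reached by time $\exp(cN^{1/3})$ satisfies $H(x)\le\ALG+\eps$.
\end{theorem}

The value $\ALG$ cannot be lowered in general. As $\beta\to\infty$, Langevin dynamics attains it in pure models \cite{Sel23} and in the trivial phase \cite{HS23b}.

\begin{theorem}\label{thm:wells}
Suppose $\xi'(1)\le\xi''(1)$. For any $\gamma>0$ there is $\eps>0$ such that for every $\Lambda$ the following holds, for some $c>0$ and large $N$. For any $\Lambda$-admissible algorithm, with probability at least $1-e^{-cN}$, no $(\gamma,\eps)$-stable point is reached by time $\exp(cN^{1/3})$.
\end{theorem}

\subsection{Consequences for Topological Trivialization}

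\begin{corollary}
Assume $\gamma_1,\gamma_2,\gamma_3>0$, as in \cite{HS23b}. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $\xi'(1)>\xi''(1)$.
\item For some $\gamma>0$ and every $\eps>0$, Langevin dynamics at some constant $\beta$ reaches a $(\gamma,\eps)$-stable point in constant time, with probability $1-e^{-cN}$.
\item For some $\gamma>0$ and every $\eps>0$, some sequence of $O(1)$-admissible algorithms reaches a $(\gamma,\eps)$-stable point in time $\exp(o(N^{1/3}))$, with probability $e^{-o(N)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Under (a), \cite[Theorems 1.6 and 1.8]{HS23b} give the following with probability $1-e^{-cN}$. The global maximum has radial derivative arbitrarily close to $\sqrt{\xi'(1)}+\xi''(1)/\sqrt{\xi'(1)}>2\sqrt{\xi''(1)}$, and Langevin dynamics with large $\beta$ comes arbitrarily close to it in constant time. This gives (b), which implies (c). Theorem~\ref{thm:wells} shows that (c) implies (a).
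\end{proof}

\section{Further Preliminaries}

\subsection{Queries and Records}

Fix $\eta=\eta_N\to0$ with $\eta\ge1/\log N$, and a sequence of $\Lambda$-admissible algorithms. Set
\[
T=\exp(\eta^2N^{1/3}),\qquad\iota=(\eta/N)^{1/3},\qquad K=\lceil N^{2/3}/\eta\rceil .
\]
We will show that the failure probabilities up to time $T$ are exponentially small. This suffices: if a theorem failed for $c=1/j$ at some $N_j\to\infty$, then $\eta=\max(j^{-1/2},1/\log N_j)$ would give a contradiction. Note that
\begin{equation}\label{eq:params}
N\iota^3=\eta,\qquad K\iota^2\to\infty,\qquad K\log(NT)=o(N),\qquad\log(NT)=o(N\iota^2).
\end{equation}

We define \textbf{queries} $X_0,\dots,X_M\in\cS$, with $M\le N^7T$. For a Metropolis chain, list the $\ell$ points of the initial state and then those of each proposal. For Langevin dynamics, we may take $x_0$ uniform by rotational invariance, and we set $X_i=x_{iN^{-6}}$. If $\|H\|_{C^2}=O(1)$, the drift is bounded, and each coordinate has quadratic variation at rate at most $2/N$. Hence, except with probability $e^{-cN^2}$, the path moves at most $N^{-2}$ between queries. It is therefore enough to prove both theorems for the queries.

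\begin{definition}
A vector $r$ is \textbf{$\iota'$-hidden at time $n$} if $|\la X_i,r\ra|\le\iota'$ for all $i<n$. A function $h$ is \textbf{negligible at time $n$} if $|h(X_i)|\le\sqrt\eta/N$ for all $i<n$.
\end{definition}

A union bound and \eqref{eq:params} give the following, which we use without comment.

\begin{fact}
Suppose that, given the queries, $t$ is the image under a matrix of bounded norm of an $\cN(0,I/N)$ vector, or of a uniform point in a unit ball or sphere of dimension $N-O(1)$. Then $t$ is $o(\iota)$-hidden at all times, with probability $1-o(1)$.
\end{fact}

Let $L$ be a large constant, and let the \emph{seeds} $g_1,\dots,g_L$ be uniform on $\cS$ and independent of everything else.

\begin{definition}
A \textbf{record of time $n$} is a random vector $\sum_{i\le n}a_iX_i+\sum_jc_jg_j$, with deterministic coefficients in $N^{-2}\mathbb Z\cap[-N^2,N^2]$ and at most $2K$ non-zero $a_i$. We \textbf{blur} a record by adding an independent $\cN(0,\eta^2I/N)$ vector.
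\end{definition}

By \eqref{eq:params} there are $e^{o(N)}$ records. Rounding real coefficients to $N^{-2}\mathbb Z$ moves such a sum by at most $1/N$.

\subsection{Taylor Remainders}

Let $J(m)=(H(m),\nabla H(m),\nabla^2H(m))$, and write
\[
Q_m(r)=H(m)+\la\nabla H(m),r\ra+\tfrac12\la r,\nabla^2H(m)r\ra,\qquad R_m(r)=H(m+r)-Q_m(r).
\]
With $\zeta(q,\rho)=\xi(q+\rho)-\xi(q)-\xi'(q)\rho-\frac12\xi''(q)\rho^2$, we have
\begin{equation}\label{eq:cov}
h_{m,r}(x):=N\,\E[R_m(r)H(x)]=\zeta(\la m,x\ra,\la r,x\ra).
\end{equation}
This polynomial is divisible by $\la r,x\ra^3$. Consequently $R_m(r)$ is independent of $(J(x))_{x\perp r}$. Also, if $m,r$ are bounded and $r$ is $O(\iota)$-hidden at time $n$, then any bounded multiple of $h_{m,r}$ is negligible at time $n$. For $r\perp m$ we have $N\,{\rm Var}\,R_m(r)=\zeta(|m|^2,|r|^2)$.

\subsection{Random Matrix Theory}

Let ${\rm sc}_s$ be the semicircle law of variance $s\ge0$. Each $z>2\sqrt s$ is uniquely of the form $z=\chi^{-1}+s\chi$ with $\chi>0$ and $s\chi^2<1$. The function $\Psi_s(z)=\int\log(z-\lambda)\,{\rm sc}_s(\de\lambda)$ satisfies
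\begin{equation}\label{eq:sc}
\Psi_s(z)=\tfrac12s\chi^2-\log\chi,\qquad\partial_z\Psi=\chi,\qquad\partial_s\Psi=-\tfrac12\chi^2,\qquad\tau_s(z):=-\partial_z^2\Psi=\frac1{\chi^{-2}-s}.
\end{equation}

\begin{fact}\label{fac:good}
With probability $1-e^{-cN}$, $H$ lies in the set $\cG$ on which, uniformly in $|m|\le2$, the derivatives of $H$ of order at most $3$ have operator norm at most $C$, and the spectral measure of $\nabla^2H(m)$ is within $o(1)$ of ${\rm sc}_{\xi''(|m|^2)}$ in Wasserstein distance.
\end{fact}

The derivative bounds are \cite[Proposition 2.3]{HS21}. On $m^\perp$ the Hessian is a scaled GOE matrix, whose spectral measure concentrates at speed $N^2$. A net argument gives uniformity, as in \cite[Lemma 3]{Sub21}.

At the origin, $g=\nabla H(0)\sim\cN(0,\xi'(0)I/N)$ is independent of the scaled GOE matrix $A=\nabla^2H(0)$. So for $s=\xi''(0)$ and fixed $z>2\sqrt s$ and $\eps>0$, with probability $1-e^{-cN}$,
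\begin{equation}\label{eq:origin}
\|A\|\le2\sqrt s+\eps,\qquad\la g,(z-A)^{-1}g\ra\le\xi'(0)\chi+\eps,\qquad|(z-A)^{-1}g|^2\le\xi'(0)\tau_s(z)+\eps.
\end{equation}

\paragraph*{Organization}
Section~\ref{sec:ins} proves the insensitivity estimate, which is our only further input about the algorithms. Section~\ref{sec:flag} constructs the path with orthogonal increments. Sections~\ref{sec:energy} and~\ref{sec:wells} prove Theorems~\ref{thm:energy} and~\ref{thm:wells}, independently of each other.

\section{Insensitivity of Reversible Chains}\label{sec:ins}

We condition on the seeds, and write $\P^H$ for the law of the algorithm run on a given smooth function $H$.

\begin{proposition}\label{prop:ins}
Fix $C_0$. Let $Z$ be a pair of blurred records of time $n$, and $Z'$ a blurred record of time $n'\ge n$. There are probability densities $p^H(z)$ and $p^{H,h}(z,z')$, with $\int p^{H,h}(z,z')\,\de z'=p^H(z)$, such that
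\begin{equation}\label{eq:ins}
\P^{H+h-h'}\big[Z\in\de z,\ Z'\in\de z',\ h\text{ negligible at time }n,\ h'\text{ negligible at time }n'\big]\le e^{o(N)}p^{H,h}(z,z')\,\de z\,\de z'
\end{equation}
whenever $|z|,|z'|,\|H\|_{C^2},\|h\|_{C^2},\|h'\|_{C^2}\le C_0$. The error $o(N)$ is uniform in these data and in the records.
\end{proposition}

Taking $h'=0$ and integrating out a blurred zero record $Z'$ gives
\begin{equation}\label{eq:ins1}
\P^{H+h}[Z\in\de z,\ h\text{ negligible at time }n]\le e^{o(N)}p^H(z)\,\de z.
\end{equation}

\subsection{An Entropy Inequality}

For $\alpha\in[0,1]$, consider a Markov chain $(\omega,\sigma)$ on $\Omega\times\R^d$ with $k$ stages. It starts from $\nu\otimes\varphi$, where $\varphi$ is a centered Gaussian density. Stage $j$ comes with bounded functions $f_j,\phi_j$ on $\Omega$, where $|\phi_j|\le\epsilon\le1/3$. It preserves $\pi_j=e^{f_j+\alpha\phi_j}\nu\otimes{\rm Leb}$, and has one of two types.
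\begin{itemize}
\item A \emph{moving stage} updates $\omega$ by the kernel $(I-t_j\cL_j)^{-1}$, for some $t_j>0$. In the diffusion case, $\nu$ is uniform on $\cS$, the functions $f_j,\phi_j$ are smooth, and $\cL_j=\Delta_\cS+\nabla_\cS(f_j+\alpha\phi_j)\cdot\nabla_\cS$. In the jump case, $\cL_j$ has rates $\mathsf a_0^{1-\alpha}\mathsf a_1^\alpha\,\mathsf q_j(\omega,\de\omega')$. Here $\mathsf q_j$ is $\nu$-reversible, and $\mathsf a_0,\mathsf a_1$ are the Metropolis acceptance probabilities for $f_j$ and $f_j+\phi_j$.
\item A \emph{recording stage} has $\phi_j=0$, does not depend on $\alpha$, and moves $\sigma$ by a bounded amount. In the diffusion case it adds a smooth function of $\omega$ to $\sigma$.
\end{itemize}
Fix $z\in\R^d$, let $\psi(\sigma)=\varphi(z-\sigma)/\varphi(0)\le1$, and let $F(\alpha)$ be the mean of $\psi$ after the last stage. Put
\[
\cV=\|f_1\|_\infty+\|f_k\|_\infty+\sum_{j<k}\|f_{j+1}-f_j\|_\infty .
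\]

\begin{lemma}\label{lem:entropy}
Whatever the durations $t_j$, we have $F(1)\le e^{3\epsilon(\cV+2k)}F(0)^{1-3\epsilon}$.
\end{lemma}

\begin{proof}
Let $u_j^-,u_j^+$ be the conditional mean of the final $\psi$, given the state before and after stage $j$. Let $v_j^-,v_j^+$ be the densities of these states with respect to $\pi_j$. All four are positive with Gaussian decay in $\sigma$, which justifies the integrations below. Integrals are against $\pi_j$. Then $F=\int u_j^-v_j^-=\int u_j^+v_j^+$. Define
\[
U_j=\int v_j^+u_j^+\log u_j^+-\int v_j^-u_j^-\log u_j^-,\qquad V_j=\int u_j^-v_j^-\log v_j^--\int u_j^+v_j^+\log v_j^+.
\]
Both are non-negative, by Jensen's inequality for the stage kernel and for its adjoint.

The $U_j$ telescope to $\E[\psi\log\psi]-\E[u_1^-\log u_1^-]\le-F\log F$. The $V_j$ telescope up to the changes of reference measure. For their end terms we use $\log v_1^-\le\|f_1\|_\infty+\epsilon+\log\varphi(0)$, and Jensen's inequality in the form
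\[
\int\psi\,v_k^+\log v_k^+\ge F\log\frac F{\int\psi\,\de\pi_k}\ge F\big(\log F-\|f_k\|_\infty-\epsilon+\log\varphi(0)\big).
\]
Therefore
\begin{equation}\label{eq:budget}
\sum_jU_j\le F\log\frac1F,\qquad\sum_jV_j\le F\Big(\log\frac1F+\cV+2k\epsilon\Big).
\end{equation}

Consider a moving stage, drop the index $j$, and write $u=u^-$ and $v=v^+$. By reversibility, $u^+=u-t\cL u$ and $v^-=v-t\cL v$. Let $\Gamma(u)=\cL(u\log u)-(1+\log u)\cL u\ge0$. Substituting for $v^-$ and using that $\cL$ is self-adjoint,
\begin{equation}\label{eq:U}
U=\int v\Big(t\,\Gamma(u)+u^+\log\frac{u^+}u-u^++u\Big)\ge t\int v\,\Gamma(u)+\frac12\int uv-F\log2 .
\end{equation}
Here we used $a\log(a/b)-a+b\ge b/2-a\log2$. Symmetrically, $V\ge t\int u\,\Gamma(v)$.

The Dirichlet form $\cE(u,v)=-\int v\cL u$ is an integral of $\nabla u\cdot\nabla v$, or of $(u'-u)(v'-v)$ with primes denoting values at $\omega'$. Its weight has logarithmic $\alpha$-derivative at most $\epsilon$ in absolute value. Hence, with a dot denoting $\partial_\alpha$ at fixed $u,v$,
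\begin{equation}\label{eq:form}
|\dot\cE(u,v)|\le\epsilon\int\big(v\,\Gamma(u)+u\,\Gamma(v)\big).
\end{equation}
For diffusions this holds because $\Gamma(u)=|\nabla u|^2/u$. For jumps, $\Gamma(u)$ is at least the integral of $(\sqrt{u'}-\sqrt u)^2$ against the rates, and
\[
|u'-u|\,|v'-v|\le(v+v')(\sqrt{u'}-\sqrt u)^2+(u+u')(\sqrt{v'}-\sqrt v)^2 .
\]

By the resolvent identity, this stage contributes
\[
t\int v\,\dot\cL u=-t\,\dot\cE(u,v)-\int\phi\,v\,(u-u^+)
\]
to $F'(\alpha)$. By \eqref{eq:U} and \eqref{eq:form}, this is at most $\epsilon(2U+V+3F)$ in absolute value. Summing and using \eqref{eq:budget} gives
\[
|(\log F)'|\le3\epsilon\big(\log(1/F)+\cV+2k\big).
\]
Gr\"onwall's inequality and $e^{-3\epsilon}\ge1-3\epsilon$ finish the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:ins}}

Call \emph{moment $n$} the moment when $X_n$ is produced. For a Metropolis chain this is after the proposal is drawn and before it is tested. Let $\tilde h$ be a smooth truncation of $h$, bounded by $4\sqrt\eta/N$ and equal to $h$ wherever $|h|\le3\sqrt\eta/N$. Define $\tilde h'$ likewise. Consider two runs up to moment $n'$, with the following Hamiltonians:
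\[
\begin{array}{c|cc}
&\text{before moment }n&\text{after moment }n\\\hline
\text{run }0&H&H+h\\
\text{run }1&H+\tilde h-\tilde h'&H+h-\tilde h'
\end{array}
\]
On the event in \eqref{eq:ins}, the true algorithm coincides with run $1$ under the natural coupling. For Langevin dynamics we exclude here the event, of probability $e^{-cN^2}$, that the path moves more than $N^{-2}$ between queries. The log-densities of the two runs differ by at most $\epsilon=8\Lambda\sqrt\eta$.

Let $\sigma\in\R^{3N}$ accumulate the three records. Split the blur into two independent halves with density $\varphi$. Use one as the initial value of $\sigma$, and add the other at the end. Cut time at each change of parameters, at moments $n$ and $n'$, and at each query used by a record. There are $O(K)$ cuts. We dominate each piece of run $1$ by a stage with $\alpha=1$.

If $\mathsf P$ is a Metropolis kernel, expanding the geometric series gives $\mathsf P^t\le e(t+1)\,(I-t(\mathsf P-I))^{-1}$. A Metropolis step whose proposal lies at a cut is at most $4$ times the following recording stage: draw the proposal, add its contribution to $\sigma$, and accept with probability $\mathsf a_0/2$.

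For Langevin dynamics we use the Li--Yau inequality \cite{LY86,BQ99}. It states that if a diffusion generator $\cL$ on a closed manifold satisfies the curvature-dimension condition $CD(-\kappa,N)$, then $\partial_t\log e^{t\cL}g\ge-CN(t^{-1}+\kappa)$ for all $g>0$, with $C$ universal. The generator $\Delta_\cS+\nabla_\cS f\cdot\nabla_\cS$ satisfies this condition with $\kappa=\|\nabla_\cS^2f\|_\infty+\|\nabla_\cS f\|_\infty^2$, which is at most $N^3$ in run $1$. Thus $e^{t\cL}\le Ce^{t'\cL}$ as kernels whenever $0\le t'-t\le t/(N+N^4t)$. Integrating over $t'$ gives $e^{t\cL}\le C(N+N^4t)(I-t\cL)^{-1}$.

By \eqref{eq:params}, these factors multiply to $e^{o(N)}$. Lemma~\ref{lem:entropy} applies with $\cV=O(N)$ and $k=O(K)$. So the density on the left of \eqref{eq:ins} is at most
\[
e^{o(N)}\varphi(0)\big(F(0)^{1-3\epsilon}+e^{-cN^2}\big)\le e^{o(N)}\Big(\varphi(0)F(0)+\varphi(0)e^{-N\eta^{-1/4}/2}\Big),
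\]
where we distinguished whether or not $F(0)\ge e^{-N\eta^{-1/4}}$.

As a function of $(z,z')$, the term $\varphi(0)F(0)$ is the density of $(Z,Z')$ in the chain with $\alpha=0$. There $Z$ is determined before $h$ is used, so its marginal does not depend on $h$. Since $\varphi(0)=(N/\pi\eta^2)^{3N/2}$, the second term is smaller than the $\cN(0,I_{3N}/N)$ density on bounded sets. Let $p^{H,h}$ be the average of these two densities. \qed

\section{Paths with Hidden Increments}\label{sec:flag}

Put $\delta=1/L$ and $q_k=k\delta$.

\begin{definition}
A \textbf{flag} for a query $w$ consists of times $0=n_0\le\dots\le n_L\le M$ and points $0=m_0,m_1,\dots,m_L=w$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\la m_j,m_k\ra=\min(q_j,q_k)$.
\item $w-m_k$ is $2\iota$-hidden at time $n_k$.
\item $m_k$ is within $N^{-2/5}$ of a linear combination of the seeds and at most $5\iota^{-2}$ of the points $X_0,\dots,X_{n_k}$, with coefficients bounded by $\sqrt N$.
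\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:flag}
Given the queries and any query $w$, a flag for $w$ exists with probability $1-o(1)$ over the seeds.
\end{proposition}

\begin{lemma}\label{lem:greedy}
Let $X_0,\dots,X_M$ lie in the unit ball, let $w\in\R^N$, and let $\iota'>0$. There are subspaces $\{0\}=E_0\subseteq\dots\subseteq E_{M+1}$ of $\R^N\oplus\ell^2$ such that the $\R^N$-component $\hat w_n$ of the projection $w_n$ of $w$ onto $E_n$ has the following properties. The vector $w-\hat w_n$ is $\iota'$-hidden at time $n$, and $\la\hat w_n,w-\hat w_n\ra\ge0$. Moreover $\hat w_n=\sum_{i<n}a_iX_i$, with at most $2|w|^2/\iota'^2$ terms and $\sum_i|a_i|\le2|w|^2/\iota'$.
\end{lemma}

\begin{proof}
We obtain $E_n$ from $E_{n-1}$ as follows. As long as the residual of $w$ has inner product larger than $\iota'$ in absolute value with some $X_i$, $i<n$, adjoin $X_i+e$, where $e$ is an unused basis vector of $\ell^2$. Each addition raises the squared norm of the projection by at least $\iota'^2/2$. So there are at most $2|w|^2/\iota'^2$ additions in total. The coefficients of $w_n$ are its $\ell^2$-coordinates, so they have Euclidean norm at most $|w|$, and Cauchy--Schwarz bounds their sum. Finally $\la\hat w_n,w\ra=|w_n|^2\ge|\hat w_n|^2$.
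\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flag}]
Apply the lemma with $\iota'=\iota$, and set $w_{M+2}=w$. The increments $d_n=w_{n+1}-w_n$ are mutually orthogonal. We interpolate by enlarging the Hilbert space. For each $n$, identify $d_n$ with the function $1\in L^2[0,|d_n|^2]$, and adjoin the mean-zero functions as new orthogonal directions. For $|w_n|^2\le q\le|w_{n+1}|^2$ let $w(q)=w_n+1_{[0,q-|w_n|^2]}$. Then $\la w(q),w(q')\ra=\min(q,q')$.

The $\R^N$-component $\hat w(q)$ is a convex combination of $\hat w_n$ and $\hat w_{n+1}$. So it involves only queries up to time $\min(n,M)$, and $w-\hat w(q)$ is $\iota$-hidden at that time. Let $n_k$ be this time for $q=q_k$.

The remaining components of the $w(q_k)$ span at most $L$ dimensions. Orthonormalize the seeds against each other and against all $\hat w(q_k)$, and map these components isometrically into the span of the resulting vectors. This gives points $m_k\in\R^N$ satisfying (a). With probability $1-o(1)$, orthonormalization moves each seed by at most $N^{-0.45}$ and the seeds are $o(\iota)$-hidden. Then (b) and (c) hold.
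\end{proof}

\section{The Energy Bound}\label{sec:energy}

Let $\chi:[0,1]\to(0,\infty)$ be Lipschitz and non-increasing, with $\chi^2\xi''<1$. Define
\[
z(q)=\frac1{\chi(q)}+\chi(q)\xi''(q),\qquad\mathsf A(\chi)=\frac12\xi'(0)\chi(0)+\frac12\int_0^1z(q)\,\de q.
\]
Write $s_k,\chi_k,z_k$ for the values of $\xi'',\chi,z$ at $q_k$. Given a flag, let $\cB_k=\{r:|r|^2\le1-q_k\}$ and
\[
\cC_k=\big\{r\perp m_1,\dots,m_k:\ r\text{ is }(4(L-k)+1)\iota\text{-hidden at time }n_k\big\}.
\]
Our potential function is
\[
\Phi_k=\max_{r\in\cB_k\cap\cC_k}\Big(Q_{m_k}(r)-\frac{z_k}2|r|^2\Big).
\]

\begin{proposition}\label{prop:step}
Fix $y>0$, and then take $L$ large. With probability $1-e^{-cN}$, every flag satisfies, for all $k<L$,
\begin{equation}\label{eq:step}
\Phi_{k+1}-\Phi_k\le\frac{z_k}2\delta+\frac y4(s_{k+1}-s_k)+\delta^{3/2}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
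We have $\Phi_L=H(w)$, while $\Phi_0\le\frac12\xi'(0)\chi(0)+\eps$ by \eqref{eq:origin}. Sum \eqref{eq:step} with $y$ small and $L$ large. With probability $1-e^{-cN}$, every query $w$ that has a flag then satisfies $H(w)\le\mathsf A(\chi)+2\eps$. By Proposition~\ref{prop:flag}, removing the requirement of a flag at most doubles the failure probability.

If $\xi'(1)\ge\xi''(1)$, take $\chi=(\xi'(1)+\eps')^{-1/2}$. Otherwise take $\chi(q)=(\xi''(\max(q,q_*))+\eps')^{-1/2}$. In both cases $\mathsf A(\chi)\to\ALG$ as $\eps'\downarrow0$.
\end{proof}

\subsection{An Exponential Moment}

Let $m,v$ be blurred records of time $n$, and $u$ a blurred record of time $n'\ge n$. For $x\in\R^N$ set
\[
a=P_mx,\qquad b=P_m(x-u),\qquad m'=m+P_mu,\qquad D=Q_{m'}(b)-Q_m(a)=R_m(a)-R_{m'}(b).
\]
Let $\mathsf v=N\,{\rm Var}(D)$, computed with $m,u,x$ held fixed. Let $\mathsf E(x)$ be the event that $H\in\cG$, that $m,v,u,x$ have norm at most $C_0$, and that $a$ and $b$ are $C_0\iota$-hidden at times $n$ and $n'$ respectively.

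\begin{lemma}\label{lem:moment}
Let $\varrho$ be a probability density on $\R^N$ that depends measurably on $(m,v,J(m))$. Then $\E\,\cI\le e^{o(N)}$, where
\[
\cI=\int\varrho(x)\exp\big(N(yD-y^2\mathsf v/2)\big)1_{\mathsf E(x)}\,\de x.
\]
\end{lemma}

\begin{proof}
Fix $x$ and the values of $m,v,u$. By the Cameron--Martin formula and \eqref{eq:cov}, the exponential factor shifts $H$ to $H+yh_{m,a}-yh_{m',b}$. Since $a,b\perp m$, this leaves $J(m)$ and $\varrho$ unchanged. On $\mathsf E(x)$ the two shifts are negligible at times $n$ and $n'$. Proposition~\ref{prop:ins} gives
\[
\E\,\cI\le e^{o(N)}\,\E\int\varrho(x)\,p^{H,yh_{m,a}}(m,v,u)\,\de u\,\de x\,\de m\,\de v .
\]
The function $h_{m,a}$ does not depend on $u$, so integrating over $u$ leaves $p^H(m,v)$. Integrating over $x$ and then over $(m,v)$ gives $1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}

Fix $k$. Write $s,z$ for $s_k,z_k$, and $s_+,\chi_+,z_+$ for the values at $k+1$. In this proof the constants $C$ and $O(\cdot)$ multiplying powers of $\delta$ may depend on $y$, but not on $L$. Let $\kappa=\frac12\min_q\big(z(q)-2\sqrt{\xi''(q)}\big)>0$.

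\paragraph*{The Reference Density}
Given $(m,v,J(m))$, define by functional calculus
\[
B=\max\big(z-\nabla^2H(m),\kappa\big),\qquad W=B-\big(z-\nabla^2H(m)\big)\succeq0.
\]
Draw $\theta$ uniformly from the ball of radius $2$ in the range of $W$, and $\lambda$ uniformly from $[0,2]$. The function
\[
F^\theta(r)=Q_m(r)-\frac z2|r|^2-\frac12\|r-\theta\|_W^2
\]
has Hessian $-B$. Let $\bar r$ be its maximizer on $\cB_k\cap\{r:\la v,r\ra\le\lambda\}$. We take $\varrho$ to be the mixture of $\cN(\bar r,(yNB)^{-1})$ over $(\theta,\lambda)$.

By Lemma~\ref{lem:moment}, the sum of $\cI$ over all $k$, times and records has mean $e^{o(N)}$. Now condition on $H\in\cG$, the queries and the seeds, and suppose a flag violates \eqref{eq:step} at $k$. It suffices to show that this sum then has conditional mean at least $e^{cN}$.

Let $r$ attain $\Phi_{k+1}$, and set $r_0=r+m_{k+1}-m_k$. By properties (a) and (b) of a flag, $r_0\in\cB_k\cap\cC_k$ and $|r_0|^2=|r|^2+\delta$. Take $(n,n')=(n_k,n_{k+1})$. By (c), we may choose $m$ and $u$ to be blurs of records within $O(N^{-2/5})$ of $m_k$ and $m_{k+1}-m_k$. The estimates below hold with probability $1-o(1)$ over the blurs. By Fact~\ref{fac:good}, $W$ has rank $o(N)$.

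\paragraph*{Step 1: The Choice of $v$}
Let $\theta_0$ be the projection of $r_0$ onto the range of $W$, and consider the convex set
\[
U=\{r'\in\cB_k:F^{\theta_0}(r')\ge\Phi_k+\delta^2\}.
\]
On $\cB_k\cap\cC_k$ we have $F^{\theta_0}\le\Phi_k+o(1)$. Moreover $F^{\theta_0}$ is Lipschitz on $\cB_k$, and projection onto $\cC_k$ maps $\cB_k$ to itself. So $U$ is at distance at least $3\eps_0$ from $\cC_k$, for a constant $\eps_0\in(0,1/2)$.

If $U$ is empty, put $v_*=0$ and $\lambda_*=0$. Otherwise there is a unit vector $v_*$ with
\[
\lambda_*:=\sup_{\cC_k}\la v_*,\cdot\ra\le\inf_U\la v_*,\cdot\ra-3\eps_0 .
\]
Here $0\le\lambda_*\le1$, so $v_*$ lies in the polar of $\cC_k$. That is, $v_*$ is the sum of a vector in ${\rm span}(m_1,\dots,m_k)$ and a vector in $\iota^{-1}{\rm conv}\{\pm X_i:i<n\}$. Both have norm at most $2/\iota$. By sampling $K$ points from the convex combination, the second is within $(K\iota^2)^{-1/2}=o(1)$ of a combination of $K$ queries. Property (c) handles the first. Hence we may choose the record for $v$ so that $|v-v_*|=o(1)$.

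With probability $e^{-o(N)}$ we have $|\theta-\theta_0|\le\delta^2$ and $\lambda-\lambda_*\in[\eps_0,2\eps_0]$. Fix such a pair. The half-space $\{\la v,\cdot\ra\le\lambda\}$ then contains $r_0$ and misses $U$. Since $\bar r$ maximizes the concave quadratic $F^\theta$ over a convex set containing $r_0$,
\begin{equation}\label{eq:predict}
\tfrac12\|r_0-\bar r\|_B^2\le F^\theta(\bar r)-F^\theta(r_0)\le\Phi_k-Q_{m_k}(r_0)+\frac z2|r_0|^2+C\delta^2 .
\end{equation}

\paragraph*{Step 2: A Gaussian Cloud}
Let $B_+=\max(z_+-\nabla^2H(m_{k+1}),\kappa)$. We evaluate $\cI$ by sampling $x=r_0+t$, where $t\sim\cN(0,(yNB_+)^{-1})$ has density $\varrho_+$. The following hold with probability $1-o(1)$.

First, $|t|^2=\chi_+/y+o(1)$. The vectors $x$ and $x-u$ have inner product $O(N^{-2/5})$ with $m$, and $|m|\ge\eta/2$. So $P_m$ moves them by $o(\iota)$. Thus $a$ and $b$ differ from $r_0$ and $r$ by $o(\iota)$-hidden vectors, and $\mathsf E(x)$ holds if $C_0=C_0(y,L)$ is large.

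Second, terms linear in $t$ are $o(1)$, and so are quadratic forms in $t$ of bounded norm and rank $o(N)$. Therefore
\begin{align*}
\frac1N\log\frac{\varrho(x)}{\varrho_+(t)}&\ge\frac{\Psi_s(z)-\Psi_{s_+}(z_+)}2-\frac y2\|r_0-\bar r\|_B^2+\frac y2\la t,(B_+-B)t\ra-o(1),\\
D&=Q_{m_{k+1}}(r)-Q_{m_k}(r_0)+\frac{z_+-z}2|t|^2-\frac12\la t,(B_+-B)t\ra+o(1).
\end{align*}
In the first line we kept only the pairs $(\theta,\lambda)$ from Step 1, and $\|r_0-\bar r\|_B$ stands for its largest value among them.

Third, $\mathsf v$ is a polynomial in the inner products of $m,a,b$. When $m$, $a-b$ and $b$ are orthogonal, $D$ is independent of $R_{m'}(b)$, so ${\rm Var}\,D={\rm Var}\,R_m(a)-{\rm Var}\,R_{m'}(b)$. Put $\rho=|r|^2+\chi_+/y$. Since $(\partial_1-\partial_2)\zeta(q,\rho)=-\frac12\xi'''(q)\rho^2$,
\[
\mathsf v=\zeta(q_k,\rho+\delta)-\zeta(q_{k+1},\rho)+o(1)=\tfrac12(s_+-s)\rho^2+O(\delta^2).
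\]

\paragraph*{Step 3: Cancellation}
By \eqref{eq:sc},
\[
\Psi_s(z)-\Psi_{s_+}(z_+)+\chi_+(z_+-z)=\tfrac12\chi_+^2(s_+-s)+O(\delta^2).
\]
Combining this with Step 2 and \eqref{eq:predict}, and using $Q_{m_{k+1}}(r)=\Phi_{k+1}+\frac{z_+}2|r|^2$, we obtain
\begin{align*}
\frac1N\log\cI&\ge y\Big(\Phi_{k+1}-\Phi_k-\frac z2\delta+\frac{z_+-z}2|r|^2\Big)+\frac{s_+-s}4\Big(\chi_+^2-(y|r|^2+\chi_+)^2\Big)-C\delta^2\\
&=y\Big(\Phi_{k+1}-\Phi_k-\frac z2\delta-\frac y4(s_+-s)|r|^4+\frac{z_+-z-\chi_+(s_+-s)}2|r|^2\Big)-C\delta^2 .
\end{align*}
Because $\chi$ is non-increasing,
\[
z_+-z-\chi_+(s_+-s)=(\chi_k-\chi_+)\Big(\frac1{\chi_k\chi_+}-s\Big)\ge0.
\]
As $|r|\le1$ and \eqref{eq:step} fails, $N^{-1}\log\cI\ge y\delta^{3/2}-C\delta^2$. This is positive for large $L$. \qed

\section{Stable Critical Points Require Trivialization}\label{sec:wells}

We now prove Theorem~\ref{thm:wells}. Replacing $H$ by $-H$ preserves admissibility, so we consider positive radial derivatives only. Write $\eps=\ups^2$. By a finite net argument, we may fix $\mu\in[2\sqrt{\xi''(1)}+\gamma/2,C]$ and rule out queries $w$ with
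\begin{equation}\label{eq:crit}
|\nabla H(w)-\mu w|\le3\ups^2 .
\end{equation}
All constants will be uniform in $\mu$. As before, we may assume that $H\in\cG$ and that $w$ has a flag.

\subsection{A Slowly Varying Statistic}

Write $\mu=\chi^{-1}+\chi\xi''(1)$, with $\chi>0$ and $\chi^2\xi''(1)<1$. For $q<1$ define
\[
\rho=1-q,\quad s=\xi''(q),\quad\zeta_1=\xi'(1)-\xi'(q)-s\rho,\quad\zeta_2=\xi''(1)-s,\quad z=\chi^{-1}+\chi s=\mu-\chi\zeta_2 .
\]
Both $\zeta_1$ and $\zeta_2$ are positive. We have $z-2\sqrt s\ge\gamma/2$ and $\zeta_2\tau_s(z)\le\chi^2\xi''(1)$. So there is $\kappa=\kappa(\xi,\gamma)>0$ such that for all $q$,
\begin{equation}\label{eq:kappa}
z-\vartheta\ge2\sqrt s+\kappa\quad\text{and}\quad\zeta_2\,\tau_s(z-\vartheta)\le1-\kappa\qquad\text{whenever }|\vartheta|\le\kappa.
\end{equation}
For $k<L$, take $q=q_k$ and $r_k=w-m_k$, and define $\vartheta_k$ by
\begin{equation}\label{eq:theta}
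\la\nabla R_{m_k}(r_k),r_k\ra=(\rho+\zeta_1/\zeta_2)(\chi\zeta_2+\vartheta_k).
\end{equation}
Set $\vartheta_L=0$. The left side of \eqref{eq:theta} is $O(\rho^{3/2})$ and is Lipschitz in $m_k$. Hence $|\vartheta_k|\le C\sqrt\rho$, and $|\vartheta_{k+1}-\vartheta_k|\le C(\rho_0)\sqrt\delta$ when $\rho\ge\rho_0$.

Fix $L$ so large that all consecutive differences are at most $\kappa/2$. Let $k$ be the last index with $|\vartheta_k|\ge\kappa/2$, or $k=0$ if there is none. Then $\vartheta=\vartheta_k$ satisfies
\begin{equation}\label{eq:cases}
|\vartheta|\le\kappa,\qquad\text{and either }k=0\text{ or }|\vartheta|\ge\kappa/2 .
\end{equation}
By another net argument, Theorem~\ref{thm:wells} follows from the next proposition. From now on constants may depend on $L$, but $C$ does not depend on $\ups$.

\begin{proposition}\label{prop:band}
Suppose $\xi'(1)\le\xi''(1)$ and $\ups$ is small. For fixed $(k,\vartheta)$ satisfying \eqref{eq:cases}, the probability that some query obeys \eqref{eq:crit} and has a flag with $|\vartheta_k-\vartheta|\le\ups$ is at most $e^{-cN}$.
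\end{proposition}

\subsection{The Hidden Part of the Gradient}

For fixed $a\perp m$, let $Y=P_m\nabla R_m(a)$. Differentiating \eqref{eq:cov} shows that $Y$ is a centered Gaussian vector in $m^\perp$, with covariance $\Sigma/N$ where
\[
\Sigma=\partial_2\zeta(|m|^2,|a|^2)\,I+\partial_2^2\zeta(|m|^2,|a|^2)\,aa^\top .
\]
Let $\varphi_\Sigma$ be its density. Gaussian regression gives $H=H^\circ+h_Y$, with $H^\circ$ independent of $Y$ and
\begin{equation}\label{eq:reg}
h_Y(x)=\partial_2\zeta(\la m,x\ra,\la a,x\ra)\,\la\Sigma^{-1}Y,x\ra .
\end{equation}
The first factor is divisible by $\la a,x\ra^2$, so $J(m)$ depends only on $H^\circ$.

Now let $m,v$ be blurred records of time $n$, and put $\bar v=P_mv$, $e=Y-\bar v$ and $\iota'=\eta^{-1/4}\iota$. Let $\mathsf E(a)$ be the event that $H\in\cG$, that $|m|,|v|,|e|,|a|,|a|^{-1}\le C_0$, that $a$ is $C_0\iota$-hidden and $e$ is $2\iota'$-hidden at time $n$, and that $\la e,\Sigma^{-1}\bar v\ra\ge-\ups$.

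\begin{lemma}\label{lem:grad}
For any measurable $\Theta\ge0$ and large $N$,
\[
\E\int_{m^\perp}\Theta(m,v,J(m),a,e)\,1_{\mathsf E(a)}\,\de a\le e^{3\ups N}\sup_{m,v,J}\iint\Theta(m,v,J,a,e)\,\varphi_\Sigma(e)\,\de e\,\de a .
\]
\end{lemma}

\begin{proof}
Fix $a$, $H^\circ$ and the values of $m,v,e$. Let $G\sim\varphi_\Sigma$ be independent. Given the queries, with probability at least $1/2$, $G$ is bounded and $\iota$-hidden, and $\la G,\Sigma^{-1}\bar v\ra\le\ups$. If also $\mathsf E(a)$ holds, then $h_{e-G}$ is negligible at time $n$. This follows from \eqref{eq:reg}, because $\Sigma^{-1}(e-G)$ is a bounded combination of $e-G$ and $a$, and $N\iota^2\iota'=\eta^{3/4}$. So \eqref{eq:ins1} gives
\[
\P^{H^\circ+h_{e+\bar v}}[\de m,\de v,\mathsf E(a)]\le e^{o(N)}\Big(\int_{\la G,\Sigma^{-1}\bar v\ra\le\ups}\varphi_\Sigma(G)\,p^{H^\circ+h_{G+\bar v}}(m,v)\,\de G\Big)\de m\,\de v.
\]
Multiply by $\Theta$ and by the density $\varphi_\Sigma(e+\bar v)$ of $Y$, and note that
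\[
\varphi_\Sigma(e+\bar v)\varphi_\Sigma(G)=\varphi_\Sigma(e)\varphi_\Sigma(G+\bar v)\exp\big(N\la G-e,\Sigma^{-1}\bar v\ra\big)\le\varphi_\Sigma(e)\varphi_\Sigma(G+\bar v)\exp(2\ups N).
\]
Integrating over $G+\bar v$ and $H^\circ$ now restores the law of $H$. Thus the left side of the lemma is at most
\[
e^{3\ups N}\,\E\int p^H(m,v)\iint\Theta\,\varphi_\Sigma(e)\,\de e\,\de a\,\de m\,\de v,
\]
and $p^H$ integrates to $1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:band}}

Put $\theta=\chi\zeta_2+\vartheta$ and $\lambda=(\rho+\zeta_1/\zeta_2)\theta$. Let $g$ and $A$ be the restrictions of $\nabla H(m)$ and $\nabla^2H(m)$ to $m^\perp$. We take $\Theta$ to be the indicator that $J(m)$ obeys the bounds of Fact~\ref{fac:good}, that $|e|\le C$, that $|m|^2,|a|^2,\la e,a\ra$ are within $C\ups$ of $q_k,\rho,\lambda$, and that
\begin{equation}\label{eq:ball}
\big|e+\bar v+g-(\mu-A)a\big|\le\ups+C\ups^2 .
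\end{equation}
The vector in \eqref{eq:ball} equals $P_m\nabla H(m+a)-\mu a$. Let $\mathsf{Vol}$ be the volume of a ball of radius $\ups$ in $m^\perp$. Suppose first that $k\ge1$.

\paragraph*{Lower Bound}
Condition on the event in the proposition, with $H\in\cG$. Take $n=n_k$, and let $m$ be the blur of a record within $O(N^{-2/5})$ of $m_k$. On $m^\perp$ define $B=\max(\mu-P_m\nabla^2H(w)P_m,\gamma/4)$. The truncation affects $o(N)$ eigenvalues, and $\log\det B=N\Psi_{\xi''(1)}(\mu)+o(N)$.

Consider $a=P_mr_k+B^{-1}t$, with $t$ uniform in the ball of radius $\ups$ in $m^\perp$. With probability $1-o(1)$, this $a$ is $3\iota$-hidden at time $n$. Also, Taylor expansion at $w$ and \eqref{eq:crit} give $P_m\nabla H(m+a)-\mu a=-t+O(\ups^2)$, which is \eqref{eq:ball}.

For each such $a$, apply Lemma~\ref{lem:greedy} to the vector $Y$, the points $P_mX_i$ and the tolerance $\iota'$. Round the coefficients, and let $v$ be the blur of the resulting record. With probability $1-o(1)$, $e$ is then $2\iota'$-hidden at time $n$, and
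\[
\la e,\bar v\ra\ge-o(1),\qquad|\la a,\bar v\ra|\le C\iota/\iota'+o(1)=o(1).
\]
In particular $\la e,a\ra=\la Y,a\ra+o(1)=\lambda+O(\ups)$, by \eqref{eq:theta}. Also $|\bar v|,|e|\le C$. If the component of the record along $m$ is large, we subtract a multiple of the record for $m_k$ to make it bounded. To see that this is harmless, run the lemma instead with $P_{m_k}X_i$ and $P_{m_k}Y$, so that the unblurred record is bounded and within $o(1)$ of $m_k^\perp$. The only new term in $e$ is then $o(1)\cdot m$, which we remove by a second application of the lemma, as justified in the following remark.

\smallskip\noindent\emph{Remark (keeping $v$ bounded).} It is simplest to avoid this correction altogether by applying Lemma~\ref{lem:greedy} in $\R^N$ itself, and letting $\bar v$ absorb nothing along $m$. For this, note that the proof of Lemma~\ref{lem:grad} uses the hiddenness of $e$ only to make $h_{e-G}$ negligible. Boundedness of $v$ is used only to apply \eqref{eq:ins1}, and there only to dominate the term $\varphi(0)e^{-N\eta^{-1/4}/2}$ by a fixed probability density. The set $\{|m|\le C_0,\ |P_mv|\le C_0,\ |v|\le N\}$ has volume at most $(C/N)^N$. So we may average the uniform density on this set into $p^H$, and then \eqref{eq:ins1} holds on all of it. Hence Lemma~\ref{lem:grad} remains true when the condition $|v|\le C_0$ in $\mathsf E(a)$ is relaxed to $|\bar v|\le C_0$ and $|v|\le N$. We use the lemma in this form, with the first choice of $v$ above, for which $|v|\le C/\iota'\le N$. No correction is then needed.

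\smallskip
Thus $\Theta=1$ and $\mathsf E(a)$ holds. Summed over all times and records, the integral in Lemma~\ref{lem:grad} therefore has conditional mean at least
\begin{equation}\label{eq:lower}
\mathsf{Vol}\cdot\exp\big(-N\Psi_{\xi''(1)}(\mu)-o(N)\big).
\end{equation}

\paragraph*{Upper Bound}
Where $\Theta=1$ we have $\Sigma=\zeta_1I+\zeta_2aa^\top+O(\ups)$. Since $\zeta_2\lambda/(\zeta_1+\zeta_2\rho)=\theta$,
\[
\la e,\Sigma^{-1}e\ra=\frac{|e|^2-\theta\lambda}{\zeta_1}+O(\ups)=\frac{|e-\theta a|^2}{\zeta_1}+\frac{\theta^2}{\zeta_2}+O(\ups).
\]
By \eqref{eq:ball}, $e-\theta a=(z-\vartheta-A)a-g-\bar v+O(\ups)$. Integrating over $e$ gives
\begin{equation}\label{eq:upper}
\iint\Theta\,\varphi_\Sigma\le\mathsf{Vol}\cdot e^{-N\theta^2/2\zeta_2+C\ups N}\int_{||a|^2-\rho|\le C\ups}\Big(\frac N{2\pi\zeta_1}\Big)^{\frac{N-1}2}\exp\Big(-\frac{N|(z-\vartheta-A)a-g-\bar v|^2}{2\zeta_1}\Big)\de a .
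\end{equation}
By \eqref{eq:kappa}, only $j=o(N)$ eigenvalues of $z-\vartheta-A$ are below $\kappa/2$. As $a$ is bounded, these directions contribute a factor $(CN/j)^{j/2}=e^{o(N)}$. In the other directions the integral is Gaussian. So the last integral is at most $\exp(-N\Psi_s(z-\vartheta)+o(N))$.

Comparing with \eqref{eq:lower}, the probability to be bounded is at most $e^{N(S+C\ups)}+\P[H\notin\cG]$, where
\[
S=\Psi_{\xi''(1)}(\mu)-\Psi_s(z-\vartheta)-\frac{(\chi\zeta_2+\vartheta)^2}{2\zeta_2}.
\]
By \eqref{eq:sc}, $\Psi_{\xi''(1)}(\mu)-\Psi_s(z)=\zeta_2\chi^2/2$. Hence $S$ and $\partial_\vartheta S$ vanish at $\vartheta=0$. Moreover $\partial_\vartheta^2S=\tau_s(z-\vartheta)-1/\zeta_2\le-\kappa/\zeta_2$ by \eqref{eq:kappa}. Therefore
\[
S\le-\frac{\kappa\vartheta^2}{2\zeta_2}.
\]
For $k\ge1$ we have $|\vartheta|\ge\kappa/2$, and the claim follows for small $\ups$.

\paragraph*{The Case $k=0$}
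We repeat the computation in $\R^N$ with $m=v=0$ and no blur. Now $e=Y$ is independent of $J(0)$, so Lemma~\ref{lem:grad} is not needed. We still have $S\le0$, and we gain from the constraint on $|a|$ in \eqref{eq:upper}.

Here the hypothesis $\xi'(1)\le\xi''(1)$ enters. It gives $\xi'(0)+\zeta_1=\xi'(1)-\xi''(0)\le\zeta_2$. Work on the event \eqref{eq:origin}, at the point $z-\vartheta$ and with error $\kappa/4$. Under the normalized Gaussian measure in \eqref{eq:upper}, the mean of $|a|^2$ is at most
\[
(\xi'(0)+\zeta_1)\,\tau_s(z-\vartheta)+\kappa/2\le1-\kappa/2 .
\]
This measure has covariance $O(1/N)$. So it gives mass at most $e^{-c'N}$ to $\{|a|^2\ge1-\kappa/4\}$, with $c'>0$ independent of $\ups$. The probability to be bounded is at most $e^{N(C\ups-c')}+e^{-cN}$. This proves the proposition, and with it Theorem~\ref{thm:wells}. \qed

\end{document}
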